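\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\cH}{\mathcal H}
\newcommand{\XX}{\mathscr X}
\newcommand{\LL}{\mathscr L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Blow-up for the real-valued defocusing wave equation]
{On blow-up for the real-valued defocusing nonlinear wave equation above critical regularity $3/2$}
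\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing wave equation $-\pa_t^2u+\Delta u=u^p$ in $\R\times\R^d$ with $p$ odd. We prove that some real-valued solution with smooth compactly supported data blows up in finite time whenever the critical Sobolev exponent exceeds $3/2$, that is, for $d=4$, $p\ge7$, for $d=5$, $p\ge5$, and for $d\ge6$, $p\ge3$. In dimensions $d\ge4$, this is every energy-supercritical case except $(d,p)=(4,5)$ and $(5,3)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the defocusing nonlinear wave equation
\begin{equation}\label{NLW}
\Box u=u^p,\qquad \Box=\pa^\alpha\pa_\alpha=-\pa_t^2+\Delta,
\end{equation}
for $u:\R^{1+d}\to\R$ and an odd integer $p\ge3$. Smooth compactly supported data generate a unique smooth solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $u$ is unbounded as $t\uparrow T_*$; see \cite{Sogge}. The energy
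\[
\int_{\R^d}\frac12|\pa_tu|^2+\frac12|\nabla u|^2+\frac{u^{p+1}}{p+1}\,\dd x
\]
is conserved. The scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda t,\lambda x)$ maps solutions to solutions and preserves the $\dot H^{s_c}$ norm, where
\[
s_c:=\frac d2-\frac2{p-1}.
\]
For $s_c\le1$, smooth solutions are global \cite{Jorgens,Struwe,Grillakis,SS}. Whether this persists in the \emph{supercritical} case $s_c>1$ was asked by Bourgain \cite{Bourgain}.

Tao \cite{Tao} found supercritical defocusing wave systems, with specially designed potentials, whose solutions blow up. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2} proved blow-up for defocusing Schr\"odinger equations by means of imploding compressible fluids. Shao, Wei and Zhang \cite{SWZ-Euler,SWZ} carried this mechanism over to the complex-valued equation $\Box u=|u|^{p-1}u$, for which the fluid is relativistic. The following ranges have been obtained so far.

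\begin{center}\small
\begin{tabular}{lcl}
\hline
 & values & range ($p$ odd)\\ \hline
Shao--Wei--Zhang \cite{SWZ} & $\C$ & $d=4$, $p\ge29$;\ \ $d\ge5$, $p\ge17$\\
Buckmaster--Chen \cite{BC} & $\C$ & $d=4$, $p=7$\\
Cadiot--Ionescu--Palasek \cite{CIP} & $\R$ & $d\ge9$, $p=3$;\ \ $d\ge7$, $p=5$;\ \ $d\ge6$, $p=7$\\
Shao--Wei--Zhang \cite{SWZ-real} & $\R$ & $d\ge4$, $p$ sufficiently large\\ \hline
\end{tabular}
\end{center}

\noindent The proofs in \cite{BC,CIP} are computer-assisted.

\subsection{Main results}

Our main theorem contains all of these ranges.

\begin{theorem}\label{Thm.main}
Let $p\ge3$ be odd and $s_c>3/2$. Equivalently, let $p$ be odd and
\[
d=4,\ p\ge7,\qquad\text{or}\qquad d=5,\ p\ge5,\qquad\text{or}\qquad d\ge6,\ p\ge3.
\]
Then there are real-valued $u_0,u_1\in C_c^\infty(\R^d)$ such that the solution of \eqref{NLW} with $(u,\pa_tu)|_{t=0}=(u_0,u_1)$ blows up in finite time.
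\end{theorem}

It follows from two independent results. Put
\[
k:=d-1,\qquad \ell:=1+\frac4{p-1},\qquad \beta_*:=\frac k{\ell+\sqrt\ell}.
\]
Assumption \ref{Ass}, stated in Section \ref{Sec.roadmap}, is the hypothesis of \cite{SWZ}. It asks for a smooth self-similar implosion of the relativistic Euler equations with exponent $\beta$.

\begin{theorem}\label{Thm.profile}
Let $k=3$ and $1<\ell\le5/3$, or let $(k,\ell)=(4,2)$ or $(5,3)$. Then $\beta_*>1$, and Assumption \ref{Ass} holds for a sequence of exponents $\beta\uparrow\beta_*$.
\end{theorem}

\begin{theorem}\label{Thm.cond}
Let $d\ge4$, let $p\ge3$ be odd, and suppose that Assumption \ref{Ass} holds for some $\beta\in(1,\beta_*)$. Then there are real-valued radial data in $C_c^\infty(\R^d)$ for which the solution of \eqref{NLW} has a finite lifespan $T$ and satisfies
\begin{equation}\label{rate}
\limsup_{t\uparrow T}\,(T-t)^{\frac{2\beta}{p-1}}u(t,0)=1,\qquad \liminf_{t\uparrow T}\,(T-t)^{\frac{2\beta}{p-1}}u(t,0)=-1.
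\end{equation}
\end{theorem}

We add some comments.

\begin{enumerate}[1.]
\item Real solutions also solve the complex-valued equation. Several cases of Theorem \ref{Thm.main} appear to be new even for complex-valued solutions, among them $p=3$ with $d=6,7,8$ and $p=5$ with $d=5,6$.

\item Theorem \ref{Thm.main} exhausts the range of the mechanism. Assumption \ref{Ass} forces $\beta<\beta_*$ by \cite[Lemma 2.1]{SWZ-Euler}, and for odd $p$ one has $\beta_*>1$ exactly when $s_c>3/2$. This range was singled out in \cite{BC}.

\item We do not reach the whole supercritical range. The cases $(d,p)=(4,5)$ and $(5,3)$, where $s_c=3/2$, and the dimension $d=3$ remain open. By the previous comment they require a different mechanism.

\item The conditional theorem of \cite{SWZ-real} assumes, in addition, a quantitative condition on the radius of analyticity of the profile, which is verified there for large $p$. Theorem \ref{Thm.cond} removes that condition.

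\item Apart from the rounding of a few explicit constants, the only numerical input consists of two short tables in Appendix \ref{App}. They list the first terms of an explicit recursion and can be checked by hand.
\end{enumerate}

\subsection{The method and related work}

As in \cite{SWZ-real}, the solution has the form $u\approx\rho f(\theta)$, where $f''+f^p=0$ and $(\rho,\theta)$ is close to the Euler implosion. This is a modulated wave train in the classical sense \cite{Luke}. The linearized equation has the rapidly oscillating potential $pf(\theta)^{p-1}$, and parametric resonance obstructs the backward energy estimate of \cite{SWZ}. In \cite{SWZ-real}, the resulting growth is compensated by analyticity.

We avoid this growth by using the Lagrangian radius of the fluid as the evolution variable, in the spirit of spatial dynamics \cite{Kirch}. The equation then becomes a wave equation for the self-adjoint Hill operator $\cH=-\pa_\theta^2-pf^{p-1}$. The first band of $\cH$ is strictly negative, and the rest of its spectrum is nonnegative. We solve an elliptic boundary value problem on the first band, and a Cauchy problem starting from the axis on its complement.

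For Theorem \ref{Thm.profile} we let $\beta\uparrow\beta_*$, following \cite{MRRS1,BC}. In this limit the sonic point merges with a saddle. The role of a divergent center manifold in such problems goes back to \cite{MRRS1} and was clarified by Kristiansen and Szmolyan \cite{KS}. We show that divergence alone suffices, with no asymptotics for the Taylor coefficients. The argument is a continuation in complex time, of the kind used in the study of confluence \cite{Glutsyuk}, followed by a comparison of signs.

\subsection{Notations and conventions}

We write $r=|x|$ and $Z=r/(T-t)$, and sum Greek indices with the metric $\operatorname{diag}(-1,1,\dots,1)$. A function is \emph{flat} if it and all its derivatives are $O((T-t)^N)$ for every $N$. We use the Briot--Bouquet theorem \cite[Chapter 11]{Hille} in the following form. If $G$ is holomorphic near $(0,0)$, $G(0,0)=0$, and $\pa_UG(0,0)$ is not a positive integer, then $zU'=G(z,U)$ has a unique holomorphic solution with $U(0)=0$. This solution depends analytically on parameters.

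\section{A roadmap of the proof}\label{Sec.roadmap}

\subsection{The leading order term of the blow-up solution}

Let $f$ solve $f''+f^p=0$ with $f(0)=1$ and $f'(0)=0$. It is even and satisfies $f(\theta+L)=-f(\theta)$, where $2L$ is its period. The function $\rho_0f(\phi_0)$ solves \eqref{NLW} up to the error $f(\phi_0)\Box\rho_0$, provided that
\begin{equation}\label{Euler}
\rho_0^{p-1}+\pa^\alpha\phi_0\pa_\alpha\phi_0=0,\qquad \pa^\alpha(\rho_0^2\pa_\alpha\phi_0)=0.
\end{equation}
For radial self-similar solutions, the ratio $v(Z)=\pa_r\phi_0/\pa_t\phi_0$ obeys
\begin{equation}\label{ODE}
Z\big[(1-Zv)^2-\ell(v-Z)^2\big]v'=(1-v^2)\big[\beta\ell(1-v^2)Z-kv(1-Zv)\big].
\end{equation}

\begin{assumption}\label{Ass}
Equation \eqref{ODE} has a solution $v:[0,\infty)\to(-1,1)$ of the form $v(Z)=Z\tilde v(Z^2)$ with $\tilde v\in C^\infty([0,\infty))$.
\end{assumption}

For $\lambda\in\R$, let $\XX_\lambda$ be the real span of the functions $(T-t)^\lambda\log^j(T-t)\,g(Z^2)$, where $j\ge0$ and $g\in C^\infty([0,\infty))$. We quote the following facts from \cite[Remark 2.2, Lemma 2.3, Proposition 2.4 and Appendix A]{SWZ}, in the numbering of the arXiv version.

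\begin{proposition}[\cite{SWZ}]\label{Prop.SWZ}
Let $k\ge3$ and $1<\beta<\beta_*$, and let Assumption \ref{Ass} hold.
\begin{enumerate}[(i)]
\item For $Z>0$ we have $v<Z$ and $Zv<1$. The functions
\[
\phi_0=(T-t)^{1-\beta}\hat\phi_0(Z),\qquad \hat\phi_0(Z)=\frac1{\beta-1}\exp\Big((\beta-1)\int_0^Z\frac{v(s)\,\dd s}{1-sv(s)}\Big),
\]
and $\rho_0=(-\pa^\alpha\phi_0\pa_\alpha\phi_0)^{1/(p-1)}=(T-t)^{-2\beta/(p-1)}\hat\rho_0(Z)$ solve \eqref{Euler}. Both $\hat\phi_0$ and $\hat\rho_0$ are positive smooth functions of $Z^2$, and $\hat\rho_0(0)=1$.
\item If $g\in\XX_\lambda$ and $h\in\XX_\mu$, then $gh\in\XX_{\lambda+\mu}$, $\Box g\in\XX_{\lambda-2}$ and $\pa^\alpha g\,\pa_\alpha h\in\XX_{\lambda+\mu-2}$.
\item For every $\lambda$, the linearized operator
\[
\LL\phi:=\pa^\alpha\Big(\rho_0^2\pa_\alpha\phi-\frac4{p-1}\rho_0^{3-p}\pa_\alpha\phi_0\,\pa^{\alpha'}\phi_0\,\pa_{\alpha'}\phi\Big)
\]
maps $\XX_\lambda$ onto $\XX_{\lambda-\beta(\ell-1)-2}$.
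\end{enumerate}
\end{proposition}

\subsection{The approximate solution}

In the next two propositions we work under the hypotheses of Theorem \ref{Thm.cond}. Let $S^m$ be the class of smooth radial functions $\psi$, defined for $Z\le3$ and small $T-t$, whose derivatives of order $j$ are $O((T-t)^{m(\beta-1)-j})$ for all $j\ge0$. Thus $\phi_0\in S^{-1}$.

\begin{proposition}\label{Prop.app}
There are smooth real radial functions $\theta$ and $z_*$, defined for $Z\le3$ and small $T-t$, with the following properties. Put $\rho:=(-\pa^\alpha\theta\pa_\alpha\theta)^{1/(p-1)}$ and $u_*:=\rho z_*$.
\begin{enumerate}[(i)]
\item $\theta-\phi_0\in S^m$ for every $m<1$, and $\rho^{-p-1}\pa^\alpha(\rho^2\pa_\alpha\theta)\in S^2$.
\item $z_*=f(\theta)+O(\theta^{-2})$, and each derivative of $u_*$ is bounded by a power of $(T-t)^{-1}$.
\item $\Box u_*-u_*^p$ is flat.
\end{enumerate}
\end{proposition}

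\subsection{Solving the nonlinear wave equation}

\begin{proposition}\label{Prop.solve}
For some $t_0<T$, equation \eqref{NLW} has a real radial solution $u$ that is smooth on the cone $\{t_0\le t<T,\ r\le T-t\}$, lateral boundary included, and satisfies $u-u_*=O((T-t)^N)$ there for every $N$.
\end{proposition}

Theorem \ref{Thm.profile} is proved in Section \ref{Sec.profile}, Proposition \ref{Prop.app} in Section \ref{Sec.app}, and Proposition \ref{Prop.solve} in Section \ref{Sec.solve}.

\subsection{Proof of main results}

\begin{proof}[Proof of Theorem \ref{Thm.cond}]
Translate time so that $t_0=0$. Extend the Cauchy data of the solution in Proposition \ref{Prop.solve} from the ball $\{r\le T\}$ to radial functions in $C_c^\infty(\R^d)$, and let $T_*$ be the lifespan of the resulting solution. By finite speed of propagation, the two solutions agree in the cone for $t<\min(T,T_*)$. The cone solution satisfies \eqref{rate}, because $\theta(t,0)\to\infty$ and $(T-t)^{2\beta/(p-1)}\rho(t,0)\to1$. Hence $T_*\le T$.

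To see that $T_*=T$ we argue as in \cite{CIP}. The energy and the radial Sobolev inequality give $|u|\lesssim r^{-(d-2)/2}$. If $T_*<T$, then $u$ is therefore bounded both inside and outside the cone, which contradicts the continuation criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm.main}]
Let $d_p=4$ for $p\ge7$, $d_5=5$ and $d_3=6$. Theorems \ref{Thm.profile} and \ref{Thm.cond} give a solution $u$ in dimension $d_p$ that satisfies \eqref{rate}. For $d>d_p$, write $x=(x',x'')\in\R^{d_p}\times\R^{d-d_p}$ and multiply the data of $u$ by a cutoff in $x''$ that equals $1$ for $|x''|\le T$. A global smooth solution with these data would equal $u(t,x')$ on $\{|x|\le T-t\}$, which is impossible by \eqref{rate}.
\end{proof}

\section{The self-similar profile}\label{Sec.profile}

Here we prove Theorem \ref{Thm.profile}. The inequality $\beta_*>1$ is checked directly. We take $\beta<\beta_*$ close to $\beta_*$.

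\subsection{The phase plane}

Put $A=k+1-\beta\ell>0$ and $B=\ell(\beta-1)>0$, and let $w=(Z-v)/(1-Zv)$. Then $\artanh w=\artanh Z-\artanh v$, and for $0<Z<1$ equation \eqref{ODE} reads
\begin{equation}\label{wODE}
(1-\ell w^2)\,\frac{\dd\artanh w}{\dd\artanh Z}=A+Bw^2-\frac{kw}Z.
\end{equation}
We introduce the variables and parameters
\[
y=\frac1Z-1,\qquad s=\frac1{\sqrt\ell\,w}-1,\qquad \delta=\frac{\sqrt\ell(\ell-1)}k(\beta_*-\beta),\qquad b=\frac{\sqrt\ell(\beta-1)}k.
\]
With $q=s(2+s)$, equation \eqref{wODE} becomes
\begin{equation}\label{sODE}
y(2+y)\,q\,\frac{\dd s}{\dd y}=k\Big(q+1-\frac1\ell\Big)M,\qquad M:=(1+s)\big(\delta-y+(1+\delta)s\big)-bq.
\end{equation}
We use $\delta>0$ as the small parameter. The sonic point is $(y,s)=(\delta,0)$, the light cone is $y=0$, and the invariant line $w=1$ is $s=\ell^{-1/2}-1$. At $\delta=0$,
\[
b=b_0:=\frac1{\sqrt\ell+1}-\frac{\sqrt\ell}k\in\Big(0,\frac12\Big),\qquad \alpha:=1-2b_0,\qquad k\alpha=2\sqrt\ell+k\frac{\sqrt\ell-1}{\sqrt\ell+1}>2.
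\]
The restriction on $(k,\ell)$ in Theorem \ref{Thm.profile} is needed only for the next lemma, which is proved in Appendix \ref{App}.

\begin{lemma}\label{Lem.div}
For $\delta=0$, equation \eqref{sODE} has no holomorphic solution near $y=0$ with $s(0)=0$ and $s'(0)=1/\alpha$.
\end{lemma}

Near the origin, the curve $M=0$ is an analytic graph $s=s^0(y)=(y-\delta)m(y,\delta)$ with $m(0,0)=1/\alpha$. Write $M=(s-s^0)\widetilde M$, where $\widetilde M=\alpha$ at $y=s=\delta=0$. The substitution $s=s^0(y)+y(y-\delta)V$ turns \eqref{sODE} into
\[
y(y-\delta)V'=F(y,V,\delta):=\frac{k(q+1-1/\ell)\widetilde M\,V}{(2+y)(2+s)(m+yV)}-(s^0)'-(2y-\delta)V.
\]
The function $F$ is holomorphic for bounded $V$ and small $y,\delta$. Moreover, $F(0,V,0)=\Lambda_0V-1/\alpha$ with $\Lambda_0=k(1-1/\ell)\alpha^2/4>0$. Let $V_*(y,\delta)$ be the zero of $F$ near $1/(\alpha\Lambda_0)$, and put $U=V-V_*$. Then
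\begin{equation}\label{UODE}
y(y-\delta)U'=\Lambda(y,U,\delta)\,U+y(y-\delta)\psi(y,\delta),
\end{equation}
where $\Lambda$ and $\psi=-\pa_yV_*$ are holomorphic near the origin, real for real arguments, and $\Lambda(0,0,0)=\Lambda_0$.

\subsection{Two solutions that enter the sonic point}

\begin{lemma}\label{Lem.plus}
For small $\delta$, the solution of \eqref{ODE} that is odd and analytic at $Z=0$ extends to all $y>\delta$, with $s>0$. It defines a solution $U_+$ of \eqref{UODE} with $U_+\to0$ as $y\downarrow\delta$.
\end{lemma}

\begin{proof}
For $v=Z\tilde v(\varkappa)$ with $\varkappa=Z^2$, equation \eqref{ODE} has the form $2\varkappa\tilde v'=\beta\ell-(k+1)\tilde v+O(\varkappa)$. The Briot--Bouquet theorem gives the local solution, which is analytic in $\delta$. As $y\to\infty$ it satisfies $s/y\to(k+1)/(A\sqrt\ell)$ and $M/(sy)\to1/k$. So for a large constant $m_0$ it starts in the region
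\[
y>\delta,\qquad 0<s<m_0(y-\delta),\qquad M>0.
\]

It stays there as $y$ decreases. It cannot reach $s=0$, where $M<0$. On $M=0$ we have $\dd M/\dd y=-(1+s)<0$. On the line $s=m_0(y-\delta)$, the inequalities $k\alpha>2$ and $k(1-b_0)>1$ give $kM\ge(2+2\delta)s+s^2$, if $m_0$ is large and $\delta$ is small. On that line we also have $m_0y(2+y)=m_0\delta(2+\delta)+(2+2\delta)s+s^2/m_0$. Hence
\[
k\Big(q+1-\frac1\ell\Big)M-m_0\,y(2+y)q\ge\Big(1-\frac1\ell-m_0\delta(2+\delta)\Big)q>0,
\]
so that $\dd s/\dd y>m_0$ there.

Thus the solution tends to the sonic point. This point is a node, and the slopes $m'$ of its eigendirections solve
\[
2\delta(2+\delta)m'^2=k(1-1/\ell)\big(m'\,\pa_sM(\delta,0)-1\big).
\]
One slope is of size $1/\delta$ and is excluded by $s<m_0(y-\delta)$. The other is $m(\delta,\delta)+O(\delta)$. So $V$ has a limit as $y\downarrow\delta$, and this limit is bounded uniformly in $\delta$. It must be a zero of $F(\delta,\cdot,\delta)$, so it equals $V_*(\delta,\delta)$.
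\end{proof}

At $y=0$, equation \eqref{UODE} has a Briot--Bouquet singularity with negative exponent. Let $U_-$ be the holomorphic solution with $U_-(0)=0$. In the variable
\[
\tau=\frac1\delta\log\frac y{\delta-y},\qquad y=\frac\delta{1+\ee^{-\delta\tau}},
\]
equation \eqref{UODE} becomes
\begin{equation}\label{tauODE}
\frac{\dd U}{\dd\tau}=-\Lambda U+y(\delta-y)\psi.
\end{equation}
Hence $U_-$ exists on $[0,\delta)$, is $O(\delta^2)$, and tends to $0$ as $y\uparrow\delta$. The corresponding curve $s_-(y)<0$ is the separatrix that joins the saddle $(0,s^0(0))$ of \eqref{sODE} to the sonic point.

\begin{lemma}\label{Lem.minus}
For all sufficiently small $\delta$, the function $U_-$ has no holomorphic extension to a neighborhood of $y=\delta$.
\end{lemma}

\begin{proof}
Fix a large $R$, and let $\delta\le1/R$. Let $\Omega$ be the strip $|\Im\tau|\le\pi/\delta$ with the two triangles
\[
|\Re\tau|+|\Im\tau\mp\pi/\delta|<R
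\]
removed. These triangles surround the poles of $y(\tau)$. We have $|y|\le C/R$ on $\Omega$ and $|y|\ge c/R$ on the triangles, with absolute constants $c,C>0$.

Every point of $\Omega$ is reached from the real axis by a segment in $\Omega$ with direction $\ee^{\pm\ii\pi/4}$. Along such a segment, \eqref{tauODE} shows that the derivative of $|U_-|$ is at most $-\frac12\Lambda_0|U_-|+O(R^{-2})$, as long as $U_-$ is small. So $U_-$ extends holomorphically to $\Omega$, with $|U_-|\lesssim R^{-2}$.

The two edges of the strip have the same image in the $y$-plane. To the left of the triangles, the values of $U_-$ on the two edges agree, because $U_-$ is holomorphic at $y=0$. If $U_-$ is also holomorphic at $y=\delta$, then they agree to the right of the triangles as well. In that case $U_-$ is a holomorphic function on the disc $|y|<c/R$, bounded independently of $\delta$. If this happened for a sequence $\delta\to0$, Montel's theorem would give a holomorphic solution of \eqref{UODE} with $\delta=0$. This contradicts Lemma \ref{Lem.div}.
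\end{proof}

\subsection{Matching at the sonic point}

In the variable $z=y-\delta$, equation \eqref{UODE} has the form
\[
zU'=G(z,U),\qquad G(0,0)=0,\qquad \kappa:=\pa_UG(0,0)=\frac{\Lambda(\delta,0,\delta)}\delta.
\]
For small $\delta$, the exponent $\kappa$ increases to infinity as $\delta\downarrow0$, and we take it as the parameter. The solutions $U_\pm$ are defined for $\pm z>0$ and depend continuously on $\kappa$. They satisfy $U_\pm=O(z)$, locally uniformly in $\kappa$. Indeed, near the origin the ratio $|U|/|z|$ decreases as $z\to0$ whenever it is large.

If $\kappa$ is not an integer, let $U_0$ be the holomorphic solution with $U_0(0)=0$. The differences $U_\pm-U_0$ solve linear equations $zD'=(\kappa+O(z))D$. So the limits
\[
c_\pm(\kappa):=\lim_{z\to0\pm}|z|^{-\kappa}(U_\pm-U_0)
\]
exist and have the sign of $U_\pm-U_0$. In particular, they vanish only if $U_\pm=U_0$, and a nonzero sign is locally constant in $\kappa$.

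\begin{lemma}\label{Lem.res}
For every large integer $n$ there is $R_n\ne0$ such that
\[
(\kappa-n)\,c_\pm(\kappa)\to(\pm1)^nR_n\qquad\text{as }\kappa\to n.
\]
\end{lemma}

\begin{proof}
Let $\nu=\kappa-n$ and $|\nu|\le1/8$. There is a polynomial $P$ of degree less than $n$, continuous in $\kappa$, with $P(0)=0$ and $G(z,P)-zP'=z^n(R(\kappa)+O(z))$. The function $\varphi=z^{-n}(U_\pm-P)$ solves
\[
z\varphi'=\nu\varphi+R(\kappa)+z\widetilde G(z,\varphi),
\]
where $\widetilde G$ is holomorphic as long as $z$ and $z^n\varphi$ are small. Since $U_\pm=O(z)$, we have $|\widetilde G|\lesssim1+|\varphi|$ along this solution. Gr\"onwall's inequality gives $|\varphi|\lesssim|z|^{-1/4}$, uniformly in $\nu$. For $\nu\ne0$, variation of constants then yields
\[
\varphi=-\frac R\nu+\Big(\frac R\nu+c'\Big)|z|^\nu+O(|z|^{\nu+1/2}),
\]
with $c'$ independent of $z$ and bounded uniformly in $\nu$. On the other hand, $z^{-n}(U_0-P)=-R/\nu+O(z)$. Hence $c_\pm=(\pm1)^n(R/\nu+c')$, and the limit holds with $R_n=R(n)$.

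Suppose that $R_n=0$. At $\kappa=n$, the function $\varphi$ then solves the regular equation $\varphi'=\widetilde G(z,\varphi)$ and has a limit at $z=0$. So $U_-$ is holomorphic at $z=0$, contrary to Lemma \ref{Lem.minus}.
\end{proof}

By Lemma \ref{Lem.minus}, $c_-$ does not vanish on $(n,n+1)$. Its sign is that of $(-1)^nR_n$ near the left endpoint and that of $(-1)^nR_{n+1}$ near the right endpoint. Therefore all $R_n$ with $n$ large have the same sign. This has two consequences.
\begin{itemize}
\item The function $c_+$ has the sign of $R_n$ near the left endpoint of $(n,n+1)$ and the sign of $-R_{n+1}$ near the right endpoint. So it vanishes somewhere in this interval.
\item The sign of $c_-$ on $(n,n+1)$ alternates with $n$.
\end{itemize}
We thus find arbitrarily large $\kappa$ with $c_+(\kappa)=0$ and $c_-(\kappa)<0$. For such $\kappa$, the solution of Lemma \ref{Lem.plus} passes analytically through the sonic point. Since $U_0>U_-$ and $y(y-\delta)<0$, it satisfies $s<s_-$ just to the left of that point.

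\subsection{Continuation through the light cone}

\begin{proof}[Proof of Theorem \ref{Thm.profile}]
Take $\kappa$ as above. For $0<y<\delta$, the solution is trapped between the solutions $s=\ell^{-1/2}-1$ and $s=s_-(y)<0$, so it exists on this whole interval. Thus $0<w<1$, and hence $|v|<1$, for $0<Z<1$.

The convex quadratic $M(0,\cdot)$ vanishes at $s_-(0)$, and it equals $(1-\ell)/(k\sqrt\ell)<0$ at $\ell^{-1/2}-1$. So it is negative in between. By \eqref{sODE}, $y\,\dd s/\dd y$ is then bounded below by a positive constant when $y$ is small and $s$ lies in a compact subset of $(\ell^{-1/2}-1,s_-(0))$. Therefore $s$ tends to one of the two endpoints as $y\downarrow0$. The only trajectory in $y>0$ that tends to the saddle is $s_-$, so $w\to1$ as $Z\uparrow1$.

Since $A+B-k=1-\ell$, equation \eqref{wODE} now gives
\[
\frac{\dd\artanh w}{\dd\artanh Z}=1+O(2-w-Z).
\]
It follows that $1-w$ decays exponentially in $\artanh Z$, and then that $\artanh v=\artanh Z-\artanh w$ has a finite limit. Hence $v(1)\in(-1,1)$.

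Finally, $(v-Z)^2-(1-Zv)^2=(Z^2-1)(1-v^2)$. So the coefficient of $v'$ in \eqref{ODE} is nonzero at $(1,v(1))$ and on $\{Z>1,\ |v|\le1\}$. As $v=\pm1$ are solutions, $v$ extends analytically to $[0,\infty)$ with $|v|<1$. This is Assumption \ref{Ass}, and $\beta\uparrow\beta_*$ as $\kappa\to\infty$.
\end{proof}

\section{The approximate solution}\label{Sec.app}

\subsection{The Hill operator}

Let $\cH=-\pa_\theta^2-pf(\theta)^{p-1}$. Its potential is even and $L$-periodic. We call $g$ \emph{antiperiodic} if $g(\theta+L)=-g(\theta)$.

\begin{lemma}\label{Lem.Hill}
The antiperiodic kernel of $\cH$ is spanned by $f'$. The spectrum of $\cH$ on $L^2(\R)$ is the union of an interval $[\lambda_0,\lambda_1]$ with $\lambda_1<0$ and a subset of $[0,\infty)$.
\end{lemma}

\begin{proof}
We use the following facts from Floquet theory \cite{Eastham}. Let $\lambda_0$ be the lowest periodic eigenvalue, and let $\lambda_1\le\lambda_2$ be the two lowest antiperiodic eigenvalues. The spectrum consists of $[\lambda_0,\lambda_1]$ and a subset of $[\lambda_2,\infty)$. An antiperiodic eigenfunction with exactly one zero in $[0,L)$ belongs to $\lambda_1$ or $\lambda_2$, and the other antiperiodic eigenvalues exceed $\lambda_2$.

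Now $\cH f'=0$ and $f'$ has one zero in $[0,L)$, so $0\in\{\lambda_1,\lambda_2\}$. Moreover, $\int_0^Lf\,\cH f=(1-p)\int_0^Lf^{p+1}<0$. Hence $\lambda_1<0=\lambda_2$.
\end{proof}

\subsection{Construction of the approximate solution}

\begin{proof}[Proof of Proposition \ref{Prop.app}]
Let $u=\rho\,z(\theta(t,x),t,x)$, where $\rho^{p-1}=-\pa^\alpha\theta\pa_\alpha\theta$ and $z(\vartheta,t,x)$ is antiperiodic in $\vartheta$. Then
\begin{equation}\label{twoscale}
\rho^{-p}(\Box u-u^p)=-\pa_\vartheta^2z-z^p+(2\mathcal D+\mathcal K)\pa_\vartheta z+\mathcal Bz,
\end{equation}
where the operators
\[
\mathcal D=\rho^{1-p}\pa^\alpha\theta\,\pa_\alpha,\qquad \mathcal K=\rho^{-p-1}\pa^\alpha(\rho^2\pa_\alpha\theta),\qquad \mathcal Bz=\rho^{-p}\Box(\rho z)
\]
act at fixed $\vartheta$. Say that a function has \emph{order $j$} if it is a finite sum of products of a smooth antiperiodic function of $\vartheta$ and an element of $\XX_{j(\beta-1)}$. We look for formal series
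\[
\theta=\sum_{n\ge0}\phi_n,\quad \phi_n\in\XX_{(2n-1)(\beta-1)},\qquad z=f(\vartheta)+\sum_{j\ge2}z_j,
\]
where $z_j$ has order $j$ and parity $(-1)^j$ in $\vartheta$.

By Proposition \ref{Prop.SWZ}, the terms in the expansion of $\mathcal D$ raise the order by $1,3,\dots$, and those of $\mathcal B$ raise it by $2,4,\dots$. By \eqref{Euler}, $\mathcal K=\sum_{n\ge1}\mathcal K_{2n+1}$ with $\mathcal K_{2n+1}\in\XX_{(2n+1)(\beta-1)}$. The difference $\mathcal K_{2n+1}-\rho_0^{-p-1}\LL\phi_n$ depends only on $\phi_0,\dots,\phi_{n-1}$. Put $\mathcal K_j=0$ for even $j$. The terms of order $0$ and $1$ in \eqref{twoscale} vanish, and those of order $j\ge2$ vanish if
\[
-\cH z_j=\mathcal K_jf'+G_j.
\]
Here $G_j$ has order $j$ and parity $(-1)^j$. It depends only on the $z_i$ with $i<j$ and the $\phi_n$ with $2n+1<j$.

If $j$ is even, the right side is orthogonal to $f'$ over a period, by parity. If $j=2n+1$, Proposition \ref{Prop.SWZ}(iii) lets us choose $\phi_n$ so that it is. In both cases Lemma \ref{Lem.Hill} provides $z_j$, of the required order and parity. Note that $G_2=(\rho_0^{-p}\Box\rho_0)f$, so $z_2$ contains no logarithm.

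We now sum the series by Borel's method, as in \cite[Section 3]{SWZ}. Multiply the $n$-th term of each series by a cutoff that equals $1$ near $t=T$ and is supported in $T-t\le T_n$. If $T_n\downarrow0$ fast enough, the sums $\theta$ and $z$ have the formal series as asymptotic expansions in the scale $S^m$, together with all derivatives in $\vartheta$. Then the right side of \eqref{twoscale} is flat, as are its derivatives in $\vartheta$. The function $z_*=z(\theta(t,x),t,x)$ has the stated properties.
\end{proof}

\section{The blow-up solution of the nonlinear wave equation}\label{Sec.solve}

In this section we prove Proposition \ref{Prop.solve}.

\subsection{Derivation of the error equation}

By \eqref{ODE}, $a:=1-v'(0)=1-\beta\ell/d>0$. Put $\gamma=a/(\beta-1)$, and define the Lagrangian radius
\[
\xi=(T-t)^a\hat\xi(Z),\qquad \hat\xi(Z)=Z\exp\int_0^Z\Big(\frac a{s-v(s)}-\frac1s\Big)\dd s.
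\]
It satisfies $\pa_t\xi=v\,\pa_r\xi$, that is, $\pa^\alpha\phi_0\pa_\alpha\xi=0$. Moreover, $\xi\phi_0^\gamma=\Theta(Z)$, where $\Theta(0)=0$ and $\Theta'>0$, because
\[
\frac{\Theta'}{\Theta}=\frac{a(1-v^2)}{(Z-v)(1-Zv)}.
\]
By Proposition \ref{Prop.app}(i), the map $(\log(T-t),Z)\mapsto(\log\theta,\xi\theta^\gamma)$ differs from the diffeomorphism given by $(\log\phi_0,\Theta(Z))$ by a term that tends to zero with all its derivatives as $t\uparrow T$. So $(\theta,\xi)$ are coordinates for $Z\le3$ and small $T-t$. Put $x_1=\Theta(3/2)$ and $x_2=\Theta(2)$. Near its vertex, the light cone lies in $\{\xi\theta^\gamma\le x_1\}$.

Let
\[
c:=(\rho^{1-p}\pa^\alpha\xi\pa_\alpha\xi)^{-1/2}\asymp\theta^{1+\gamma},\qquad X:=c^{-1}\pa_\xi.
\]
We claim that a radial function $u=u_*+\rho\psi$ solves \eqref{NLW} for $r>0$ if and only if
\begin{equation}\label{error}
X^2\psi+\frac k{c\xi}X\psi+a_0\pa_\theta X\psi+\cH\psi+a_1X\psi+a_2\pa_\theta\psi+a_3\psi=F_*+\mathcal N(\psi).
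\end{equation}
Here $F_*=-\rho^{-p}(\Box u_*-u_*^p)$ is flat, $\mathcal N(\psi)=(z_*+\psi)^p-z_*^p-pz_*^{p-1}\psi$, and the coefficients are smooth and satisfy
\begin{equation}\label{coef}
\begin{gathered}
|\pa_\theta\log c|+|\pa_\theta^2\log c|+|X\log c|+|a_0|+|\pa_\theta a_0|+|a_1|\lesssim\theta^{-1},\\
|a_2|+|a_3|\lesssim\theta^{-2}.
\end{gathered}
\end{equation}
To see this, expand
\[
\rho^{-p}\Box(\rho\psi)=\rho^{-p-1}\pa^\alpha(\rho^2\pa_\alpha\psi)+(\rho^{-p}\Box\rho)\psi
\]
by the chain rule. The coefficient of $\pa_\theta^2\psi$ is exactly $-1$. The remaining coefficients are
\[
a_0=2c\rho^{1-p}\pa^\alpha(\theta-\phi_0)\pa_\alpha\xi,\qquad a_2=\mathcal K,\qquad a_3=\rho^{-p}\Box\rho+pf(\theta)^{p-1}-pz_*^{p-1},
\]
and $a_1$, which collects the other first order terms in $\xi$. Only one of these terms could be singular on the axis, namely
\[
c\rho^{1-p}\Big(\frac kr\pa_r\xi-\frac k\xi\pa^\alpha\xi\pa_\alpha\xi\Big)=\frac{k\,c\rho^{1-p}\pa_r\xi}{T-t}\Big(\frac1Z-\frac{a(1-v^2)}{Z-v}\Big),
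\]
and the last bracket is smooth. Each of $\pa_\theta$ and $X$ gains a factor $\theta^{-1}$ on $S^m$, so \eqref{coef} follows from Proposition \ref{Prop.app}.

Next we extend the equation to a strip. For a large constant $\Sigma$, let
\[
\xi_1=x_1\Sigma^{-\gamma},\qquad \bar\theta=(\theta^2+\Sigma^2)^{1/2},\qquad \sigma=(\xi+\bar\theta^{-\gamma})^{-1/\gamma}.
\]
On the strip $\R_\theta\times[0,\xi_1]$ we have $\Sigma\lesssim\sigma\le\bar\theta$. Let $\chi=\chi_1(\theta/\Sigma)\chi_2(\xi\theta^\gamma)$ be a smooth cutoff with values in $[0,1]$. We take it equal to $1$ on
\[
\mathcal R:=\{\theta\ge\Sigma,\ \xi\theta^\gamma\le x_1\}
\]
and supported in $\{\theta\ge\Sigma/2,\ \xi\theta^\gamma\le x_2\}$, where $\sigma\asymp\theta$. Replace $c$ by $\chi c+(1-\chi)\sigma^{1+\gamma}$, and multiply $a_0,\dots,a_3$, $F_*$ and $\mathcal N$ by $\chi$. We keep the same notation. Equation \eqref{error} is unchanged on $\mathcal R$ and is now defined on the whole strip. There, $c\asymp\sigma^{1+\gamma}$, and \eqref{coef} holds with $\sigma$ in place of $\theta$.

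\subsection{The weights}

Let $K$ be a large constant. Let $N:[0,\infty)\to[K^2,\infty)$ be a smooth function that tends to infinity, with $N(0)=K^2$, $0\le N'\le1$, $|N''|\le1$, and bounded higher derivatives. We choose first $K$, then $N$, and then $\Sigma$. Implicit constants are independent of all three. Define
\[
\xi_0=\bar\theta^{-\gamma-3/4},\qquad \zeta=\xi+\tfrac12\xi_0\ee^{-\xi/\xi_0},\qquad W=\exp\int_0^{\log(1/\zeta)}N(s)\,\dd s,
\]
\[
\mu=K\,X\log\zeta,\qquad \nu=-X\log W=K^{-1}N(\log(1/\zeta))\,\mu.
\]
The weight $W$ is larger than every power of $\sigma$. Except near the axis, it depends essentially on $\xi$ alone. We call a positive function $\omega$ \emph{slowly varying} if $|\pa_\theta\omega|+|\pa_\theta^2\omega|\lesssim\sigma^{-1}\omega$.

\begin{lemma}\label{Lem.weights}
The functions $c,\sigma,\mu,\nu$ are slowly varying, $W\ge\sigma^{\gamma K^2}$, and
\begin{equation}\label{wbounds}
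K\sigma^{-1}\lesssim\mu\le\nu/K,\qquad |X\mu|+|\pa_\theta\log W|+|\pa_\theta^2\log W|\lesssim\mu^2.
\end{equation}
Moreover, $\epsilon_0:=\sup\nu^{1/2}$ tends to $0$ as $\Sigma\to\infty$.
\end{lemma}

\begin{proof}
Let $y=\xi/\xi_0$ and $\mu_0=\mu/K$. We have $\pa_\xi\zeta=1-\frac12\ee^{-y}\in[\frac12,1]$, $\zeta\asymp\xi_0(1+y)$, and $\sigma^{-\gamma-3/4}\lesssim\zeta\le\sigma^{-\gamma}$. This gives the lower bound on $W$ and
\[
\sigma^{-1}\lesssim\mu_0\asymp(c\zeta)^{-1}\lesssim\sigma^{-1/4}.
\]
Since $N(\log(1/\zeta))\lesssim K^2\log\sigma$, it follows that $\nu\lesssim K^2\sigma^{-1/4}\log\sigma$, so $\epsilon_0\to0$.

Direct differentiation gives $|X\log\mu_0|\lesssim\mu_0$ and, for $j=1,2$,
\[
|\pa_\theta^j\log\pa_\xi\zeta|+|\pa_\theta^j\log\zeta|\lesssim\bar\theta^{-1}\ee^{-y/2}.
\]
Together with \eqref{coef}, this proves slow variation. Finally, $\mu_0^{-2}\lesssim\bar\theta^{2+2\gamma}\zeta^2\lesssim\bar\theta^{1/2}(1+y)^2$. Hence $|\pa_\theta^j\log\zeta|\lesssim\sigma^{-1/2}\mu_0^2$, and so $|\pa_\theta^j\log W|\lesssim\sigma^{-1/2}(\log\sigma)\mu^2$.
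\end{proof}

From now on, $\|\cdot\|$ and $\ip\cdot\cdot$ refer to $L^2(\R_\theta)$. Let $\Pi$ be the spectral projection of $\cH$ onto $[\lambda_0,\lambda_1]$. By Lemma \ref{Lem.Hill},
\[
\cH=\cH_+-\cH_-,\qquad \cH_+:=\cH(1-\Pi)\ge0,\qquad \cH_-:=-\cH\Pi\ge|\lambda_1|\Pi.
\]

\begin{lemma}\label{Lem.comm}
Let $\omega,\omega_1$ be slowly varying and $\Sigma$ large. For $S\in\{\Pi,\cH_-\}$,
\begin{equation}\label{c1}
\|\omega Sg\|\lesssim\|\omega g\|_{H^{-1}},\qquad \|\omega_1[S,\omega]g\|\lesssim\|\sigma^{-1}\omega\omega_1g\|_{H^{-1}}.
\end{equation}
Moreover,
\begin{align}
|\ip{\cH_\pm g}{\omega^2g}-\ip{\cH_\pm\omega g}{\omega g}|&\lesssim\|\sigma^{-1}\omega g\|^2,\label{c2}\\
\|\omega\cH_+g\|_{H^{-1}}&\lesssim\ip{\cH_+\omega g}{\omega g}^{1/2}+\|\sigma^{-1}\omega g\|,\label{c3}\\
\|\mu g\|_{H^1}&\lesssim\ip{\cH_+g}g^{1/2}+\|\mu g\|.\label{c4}
\end{align}
\end{lemma}

\begin{proof}
The operators $\cH^j\Pi$ are contour integrals of the resolvent around the isolated band. By Floquet theory, the kernel of the resolvent decays exponentially away from the diagonal. By local elliptic estimates, the kernels of $\Pi$ and $\cH_-$ are therefore smooth and decay exponentially with all their derivatives. On the other hand, $\omega(\theta)/\omega(\theta')\le\ee^{C|\theta-\theta'|/\Sigma}$. Schur's test now gives \eqref{c1}.

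The difference in \eqref{c2} is a double commutator. For $\cH_-$, its kernel carries the factor $(\omega(\theta)-\omega(\theta'))^2$, and Schur's test applies again. For $\cH$, it equals $-\|(\pa_\theta\omega)g\|^2$.

The nonnegative form of $\cH_+$ is bounded on $H^1$, so $\|\cH_+g\|_{H^{-1}}^2\lesssim\ip{\cH_+g}g$. Also $\|[\cH_+,\omega]g\|_{H^{-1}}\lesssim\|\sigma^{-1}\omega g\|$. These two bounds give \eqref{c3}. Combined with $\|\mu g\|_{H^1}\lesssim\|\cH_+(\mu g)\|_{H^{-1}}+\|\mu g\|$ and $\mu\le1$, they give \eqref{c4}.
\end{proof}

\subsection{Energy estimates for the linearized wave equation}

Put $h=W\psi$ and $g=WX\psi$. Then \eqref{error} becomes
\begin{equation}\label{system}
\begin{aligned}
\pa_\xi h&=c\,(g-\nu h),\\
\pa_\xi g+\frac k\xi g&=c\,\big(-\cH h-\nu g-a_0\pa_\theta g+R+F\big),
\end{aligned}
\end{equation}
with $F=WF_*+W\mathcal N(h/W)$. The term $R$ is linear in $(g,h,\pa_\theta h)$, and by \eqref{coef} and \eqref{wbounds},
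\begin{equation}\label{Rbound}
|R|\lesssim\mu|g|+\mu^2(|h|+|\pa_\theta h|).
\end{equation}

In this subsection $F$ is a given function. We remove a thin tube around the axis and work on $\R\times[\varepsilon,\xi_1]$. There the coefficients are bounded with all their derivatives, and \eqref{system} is equivalent to a second order equation that is strictly hyperbolic in the $\xi$-direction. So the Cauchy problem from $\xi=\varepsilon$ is well posed for $(h,g)\in H^1\times L^2$.

Let $h_-=\Pi h$, $g_-=\Pi g$ and $\omega=(c\nu)^{1/2}$. Define the following functions of $\xi$:
\begin{align*}
E&=\|g\|^2+\ip{\cH_+h}h+\|\mu h\|^2,\\
D_+&=\|\omega g\|^2+\ip{\cH_+\omega h}{\omega h}+\|\mu\omega h\|^2,\\
D_-&=\|c^{1/2}h_-\|^2+\|c^{1/2}g_-\|^2+\|\xi^{-1}c^{-1/2}g_-\|^2,\\
\Phi&=\|(c/\nu)^{1/2}F\|^2.
\end{align*}

\begin{proposition}\label{Prop.linear}
Let $K$ be large, and let $\Sigma$ be large depending on $K$. For every $\varepsilon\in(0,\xi_1)$ and $F\in L^2(\R\times[\varepsilon,\xi_1])$, system \eqref{system} has a unique solution with
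\begin{equation}\label{BC}
g(\varepsilon)=0,\qquad \eta:=h(\varepsilon)\in\Ran\Pi,\qquad h_-(\xi_1)=0.
\end{equation}
With a constant independent of $\varepsilon$, it satisfies
\[
\|\eta\|^2+\sup E+\int D_+\,\dd\xi\lesssim\int\Phi\,\dd\xi.
\]
\end{proposition}

\begin{proof}
Consider a solution on $[\varepsilon,\xi']$, where $\xi'\le\xi_1$, that satisfies the first two conditions in \eqref{BC}. We first prove
\begin{equation}\label{apriori}
\|\eta\|^2+\sup E+\int(D_++D_-)\lesssim\int\Phi+\|h_-(\xi')\|^2.
\end{equation}
By density we may assume that $F$ is smooth and compactly supported.

\smallskip
{\bf Step 1.} The hyperbolic estimate. In the derivative of $E$, the two terms $\ip{cg}{\cH_+h}$ cancel, and we get
\begin{align*}
\tfrac12\pa_\xi E={}&-\frac k\xi\|g\|^2-\|\omega g\|^2-\ip{\cH_+h}{\omega^2h}-\|\mu\omega h\|^2+\ip{cg}{\cH_-h}+\ip{cg}F\\
&+\tfrac12\ip{\pa_\theta(ca_0)g}g+\ip{cg}{R+\mu^2h}+\ip{c\mu(X\mu)h}h.
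\end{align*}
By \eqref{c2} and \eqref{wbounds}, $\ip{\cH_+h}{\omega^2h}=\ip{\cH_+\omega h}{\omega h}+O(K^{-2}D_+)$. By \eqref{c4} applied to $\omega h$, we have $\|\mu\omega\pa_\theta h\|^2\lesssim D_+$. Since $c\mu\le\omega^2/K$, the second line is therefore $O(K^{-1}D_+)$. By \eqref{c1},
\[
|\ip{cg}{\cH_-h}|=|\ip{cg_-+[\Pi,c]g}{\cH_-h_-}|\lesssim D_-+K^{-1}D_+.
\]
Finally, $|\ip{cg}F|\le(D_+\Phi)^{1/2}$. For large $K$ we conclude that $\pa_\xi E+D_+\lesssim D_-+\Phi$, in the sense that the left side is at most a constant times the right side. Since $\cH_+\eta=0$, we have $E(\varepsilon)\le\|\eta\|^2$. Hence
\begin{equation}\label{hyp}
\sup E+\int D_+\lesssim\|\eta\|^2+\int(D_-+\Phi).
\end{equation}

\smallskip
{\bf Step 2.} The elliptic estimate. Apply $\Pi$ to \eqref{system} and use $\Pi\cH_+=0$. This gives
\[
\pa_\xi h_-=c(g_-+r_1),\qquad \pa_\xi g_-=c(G+r_2),\qquad G:=\cH_-h_--\frac k{c\xi}g_-,
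\]
where
\begin{align*}
cr_1&=[\Pi,c]g-c\nu h_--[\Pi,c\nu]h,\\
cr_2&=[\Pi,c](\cH_-h_--\cH_+h)+\Pi\big(c(-\nu g-a_0\pa_\theta g+R+F)\big).
\end{align*}
We bound these terms by \eqref{c1}, using $\sigma^{-1}\lesssim\mu\le\nu\le\epsilon_0\nu^{1/2}$. The terms containing $\cH_+h$ and $a_0\pa_\theta g$ are estimated in $H^{-1}$, the former by \eqref{c3}. The commutator $[\Pi,c\nu]h$ contributes $\|\sigma^{-1}\nu c^{1/2}h\|\lesssim\epsilon_0\|\mu\omega h\|$. The result is
\begin{equation}\label{r12}
\|c^{1/2}r_1\|^2+\|c^{1/2}r_2\|^2\lesssim\epsilon_0^2(D_++D_-+\Phi).
\end{equation}

Now consider
\[
Q:=\ip{\cH_-h_-}{g_-}-\frac k{2\xi}\|c^{-1/2}g_-\|^2.
\]
Its derivative is
\[
\pa_\xi Q=\ip{c(g_-+r_1)}{\cH_-g_-}+\ip{cG}{G+r_2}+\frac k{2\xi^2}\|c^{-1/2}g_-\|^2+\frac k{2\xi}\ip{(X\log c)g_-}{g_-}.
\]
The last term is $O(\Sigma^{-1}D_-)$. By \eqref{c1}, \eqref{c2} and $\cH_-\ge|\lambda_1|\Pi$, we have for large $\Sigma$
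\[
\ip{cg_-}{\cH_-g_-}\gtrsim\|c^{1/2}g_-\|^2,\qquad \|c^{1/2}h_-\|\lesssim\|c^{1/2}\cH_-h_-\|\le\|c^{1/2}G\|+k\|\xi^{-1}c^{-1/2}g_-\|.
\]
With \eqref{r12}, it follows that $\pa_\xi Q\ge c_1D_--C\epsilon_0^2(D_++\Phi)$ for some $c_1>0$. Since $Q(\varepsilon)=0$ and $Q(\xi')\le C\|h_-(\xi')\|E(\xi')^{1/2}$, we obtain
\begin{equation}\label{ell}
\int D_-\lesssim\|h_-(\xi')\|\sup E^{1/2}+\epsilon_0^2\int(D_++\Phi).
\end{equation}
Integrating $\pa_\xi\|h_-\|^2=2\ip{h_-}{c(g_-+r_1)}$ also gives
\begin{equation}\label{trace}
\|\eta\|^2\lesssim\|h_-(\xi')\|^2+\int D_-+\epsilon_0^2\int(D_++\Phi).
\end{equation}
For small $\epsilon_0$, the bounds \eqref{hyp}, \eqref{ell} and \eqref{trace} imply \eqref{apriori}.

\smallskip
{\bf Step 3.} Existence. For $F=0$, let $\mathcal T_{\xi'}$ be the map $\eta\mapsto h_-(\xi')$ on $\Ran\Pi$. Since $\Ran\Pi\subset H^1$, these operators are bounded and norm continuous in $\xi'$. They are uniformly bounded below by \eqref{apriori}, and $\mathcal T_\varepsilon$ is the identity. By the method of continuity, $\mathcal T_{\xi_1}$ is invertible. So for any $F$, exactly one choice of $\eta$ gives $h_-(\xi_1)=0$. The estimate is \eqref{apriori} with $\xi'=\xi_1$.
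\end{proof}

\subsection{Solving the error equation}

\begin{lemma}\label{Lem.weak}
For suitable $K$, $N$ and $\Sigma$, equation \eqref{error} has a real-valued distributional solution $\psi$ in $\{\xi>0\}$ that is continuous on $\R\times[0,\xi_1]$. It is $O(\sigma^{-j})$ for every $j$. Its trace $\psi(\cdot,0)$ is smooth, and each derivative of the trace is $O(\bar\theta^{-j})$ for every $j$.
\end{lemma}

\begin{proof}
Fix $K$ as in Proposition \ref{Prop.linear}, with $\gamma K^2\ge4$. The function $F_*$ is flat, and $\log(1/\zeta)\le(\gamma+1)\log\theta$ on its support. So we can let $N$ grow so slowly that $W|F_*|\le C_K\theta^{-2}$, with $C_K$ independent of $\Sigma$. On the support of $F_*$ we have $c/\nu\lesssim\theta^{2+\gamma}$ and $\xi\lesssim\theta^{-\gamma}$. Hence
\[
\int\|(c/\nu)^{1/2}WF_*\|^2\,\dd\xi\lesssim C_K^2\,\Sigma^{-1}.
\]

Let $\|(h,g)\|_*^2=\sup E+\int D_+$. By \eqref{c4}, $\|\mu h\|_{L^\infty}\lesssim\|(h,g)\|_*$. For two elements $(h,g)$ and $(\tilde h,\tilde g)$ of the unit ball, we therefore have
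\[
(c/\nu)^{1/2}W\,|\mathcal N(h/W)-\mathcal N(\tilde h/W)|\lesssim\frac{|h|+|\tilde h|}{W\mu\nu}\,\mu\omega|h-\tilde h|\lesssim\Sigma^{-1}\mu\omega|h-\tilde h|,
\]
because $W\mu^2\nu\gtrsim\sigma$. For large $\Sigma$, Proposition \ref{Prop.linear} and the contraction principle give a solution $(h_\varepsilon,g_\varepsilon)$ of the nonlinear system \eqref{system}, \eqref{BC}. It lies in the unit ball, and $\|\eta_\varepsilon\|\le1$.

Extend $h_\varepsilon$ by $\eta_\varepsilon$ for $\xi<\varepsilon$. On compact intervals in $\theta$, the functions $h_\varepsilon$ are bounded in $L^\infty_\xi H^1_\theta$, and $\pa_\xi h_\varepsilon$ is bounded in $L^\infty_\xi L^2_\theta$. So along a sequence $\varepsilon\to0$ they converge locally uniformly on $\R\times[0,\xi_1]$. The limit $h$ satisfies $|h|\lesssim\sigma$ and $h(\cdot,0)\in\Ran\Pi\subset\bigcap_jH^j$. Then $\psi=h/W$ has the stated properties.
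\end{proof}

\subsection{Smoothness up to the light cone}

\begin{proof}[Proof of Proposition \ref{Prop.solve}]
Let $\tilde u=\rho\psi$, with $\psi$ from Lemma \ref{Lem.weak}. For small $\tau_0$, the trapezoid
\[
\mathcal P=\{(t,r):0\le r\le\tau_0/4,\ t\in I_r\},\qquad I_r=(T-\tau_0+r,\,T-r),
\]
lies in $\mathcal R$. On $\mathcal P$, the function $\tilde u$ is continuous and $O((T-t)^j)$ for every $j$, and $\tilde u(\cdot,0)$ is smooth and flat. For $r>0$ it solves, in the sense of distributions,
\begin{equation}\label{radial}
\pa_r^2\tilde u+\frac kr\pa_r\tilde u-\pa_t^2\tilde u=\mathcal G:=(u_*+\tilde u)^p-u_*^p-(\Box u_*-u_*^p).
\end{equation}

Let $\|\cdot\|_{n,r}$ be the norm in $L^2\big(I_r,(T-t+2r)^{-2n}\dd t\big)$. If $\varphi$ is a $C^2$ solution of \eqref{radial} with some right side $\mathcal G$, then
\[
\tfrac12\pa_r(\varphi_r^2+\varphi_t^2)-\pa_t(\varphi_r\varphi_t)\le\mathcal G\varphi_r.
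\]
The weight decreases along both characteristic directions as $r$ grows, and the intervals $I_r$ shrink at unit speed. Hence
\begin{equation}\label{side}
\|(\varphi_t,\varphi_r)\|_{n,r}\le\|(\varphi_t,\varphi_r)\|_{n,0}+\int_0^r\|\mathcal G\|_{n,r'}\,\dd r'.
\end{equation}
We apply this, on slightly smaller trapezoids, to the time derivatives of a mollification $\varphi$ of $\tilde u$ in $t$. Such a $\varphi$ is bounded, so \eqref{radial} forces $\varphi_r=r^{-k}\int_0^r(\varphi_{tt}+\mathcal G)\,r'^k\,\dd r'$, where $\mathcal G$ is now the mollified right side. Thus $\varphi$ is $C^2$ up to the axis, with $\varphi_r(t,0)=0$.

Let $\mathcal Y_j$ be the class of functions $\varphi$ with $\sup_r\|\pa_t^i\varphi\|_{n,r}<\infty$ for all $n$ and all $i\le j$. Removing the mollification in \eqref{side}, we find that $\mathcal G\in\mathcal Y_j$ implies $\tilde u\in\mathcal Y_{j+1}$ and $\pa_r\tilde u\in\mathcal Y_j$. On $\mathcal P$ we have $T-t+2r\asymp T-t$ and $|I_r|\ge\tau_0/2$. So $\mathcal Y_j$ is an algebra for $j\ge1$, and it is stable under multiplication by $u_*$. We know that $\mathcal G\in\mathcal Y_0$. By induction, $\tilde u$ and $\pa_r\tilde u$ belong to every $\mathcal Y_j$.

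Hence all time derivatives of $\tilde u$ and $\pa_r\tilde u$ are bounded on $\mathcal P$. Away from the axis, \eqref{radial} then bounds all derivatives of $\tilde u$, up to the light cone. Near the axis, smoothness in $(t,x)$ follows by elliptic regularity from $\Delta\pa_t^j\tilde u=\pa_t^j(\pa_t^2\tilde u+\mathcal G)$. So $u=u_*+\tilde u$ is the required solution, with $t_0=T-\tau_0/4$.
\end{proof}

\appendix
\section{Divergence of the series at the saddle-node}\label{App}

We prove Lemma \ref{Lem.div}. Throughout, $\delta=0$, $b=b_0$ and $\lambda:=\ell/(k(\ell-1))$. Equation \eqref{sODE} can be written as
\[
M=\lambda qJ,\qquad J:=y(2+y)s'-kM,\qquad M=\alpha s+(1-b)s^2-y-ys.
\]
Let $s=\sum_{n\ge1}s_ny^n$ be a solution with $s_1=1/\alpha$, and denote the coefficients of $q,M,J$ in the same way. Then
\[
M_1=0,\quad q_1=J_1=2s_1,\quad M_2=4\lambda s_1^2=\alpha s_2+bs_1^2,\quad q_2=2s_2+s_1^2,\quad J_2=4s_2+s_1-kM_2.
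\]
For $n\ge3$, with $C_n:=\sum_{j=2}^{n-2}s_js_{n-j}$,
\begin{equation}\label{rec}
\begin{aligned}
M_n&=\lambda\sum_{j=1}^{n-1}q_jJ_{n-j},&\qquad \alpha s_n&=M_n-s_1s_{n-1}-(1-b)C_n,\\
q_n&=2s_n+2s_1s_{n-1}+C_n,& J_n&=2ns_n+(n-1)s_{n-1}-kM_n.
\end{aligned}
\end{equation}
It suffices to show that $|s_n/s_{n-1}|\to\infty$.

\subsection{The cases $k=3$ and $k=4$}

Let $\tau_j=J_j/s_j$. Then $s_1,s_2>0$ and $\tau_1=2$. Let $n\ge3$, and suppose that $s_j>0$ and $\tau_j\ge0$ for $j<n$. Since $q_j\ge2s_j$,
\[
M_n\ge2\lambda(2+\tau_{n-1})s_1s_{n-1}+\lambda\sum_{j=2}^{n-2}(\tau_j+\tau_{n-j})s_js_{n-j}.
\]
Suppose that some $\vartheta\in(0,1)$ satisfies
\begin{equation}\label{cond}
2\lambda\vartheta(2+\tau_{n-1})\ge1,\qquad \lambda\vartheta(\tau_j+\tau_{n-j})\ge1-b\quad(2\le j\le n-2).
\end{equation}
Then \eqref{rec} gives $\alpha s_n\ge(1-\vartheta)M_n>0$, and therefore
\begin{equation}\label{step}
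\tau_n\ge2n-\frac{k\alpha}{1-\vartheta},\qquad \frac{s_n}{s_{n-1}}\ge2\lambda(1-\vartheta)s_1^2\,\tau_{n-1}.
\end{equation}
So the series diverges if one $\vartheta$ works for all large $n$.

\smallskip
\emph{The case $k=3$, $1<\ell\le5/3$.} Here $\lambda\ge5/6$, $0<b<1/6$, $k\alpha\le3$, and
\[
\tau_2=1+6b+\frac{(1-2b)(1-5b)}{4\lambda-b}.
\]
If $\ell\le3/2$, then $b\ge1/30$. If $\ell\ge3/2$, then $\lambda\le1$, so $\tau_2\ge1+6b+(1-7b)/4$. In both cases $\tau_2\ge6/5$. For $n=3$, condition \eqref{cond} holds with $\vartheta=1/5$, and we get $\tau_3\ge9/4$. For $n\ge4$ it holds inductively with $\vartheta=1/2$, and we get $\tau_n\ge2n-6\ge2$.

\smallskip
\emph{The case $(k,\ell)=(4,2)$.} Here $\lambda=1/2$, $b=\frac34\sqrt2-1=0.06066\ldots$ and $k\alpha<3.515$. The recursion gives the following rounded values.
\[
\begin{array}{c|ccccc}
j&1&2&3&4&5\\ \hline
s_j&1.1381&2.8587&8.2439&36.279&267.47\\
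J_j&2.2761&2.2111&13.192&119.22&1537.5
\end{array}
\]
Thus $\tau_2>0.75$, $\tau_3>1.5$, and $\tau_4,\tau_5>2.5$. For $n\ge6$ we have inductively $\tau_j+\tau_{n-j}\ge3$ for $2\le j\le n-2$. So \eqref{cond} holds with $\vartheta=0.63$, and \eqref{step} gives $\tau_n\ge2n-9.5\ge2.5$.

\subsection{The case $(k,\ell)=(5,3)$}

Here $\lambda=3/10$, $b=(3\sqrt3-5)/10$ and $\alpha=0.96076\ldots$. The coefficients now change sign. Their rounded values are as follows.
\[
\begin{array}{c|rrr}
j&s_j&q_j&J_j\\ \hline
1&1.0408&2.0817&2.0817\\
2&1.3310&3.7453&-0.1353\\
3&0.9046&4.5798&-3.1826\\
4&-2.0377&-0.4208&-17.190\\
5&-15.612&-33.058&-90.473\\
6&-83.319&-203.74&-573.81\\
7&-497.55&-1213.8&-4420\\
8&-3629&-8539&-40317\\
9&-31931&-72828&-4.246\cdot10^5
\end{array}
\]
Put $\sigma_j=-s_j$, $\eta_j=-q_j$ and $t_j=-J_j$. We prove by induction that for $j\ge8$,
\begin{equation}\label{ind}
\tfrac34j\le\frac{\sigma_j}{\sigma_{j-1}}\le\tfrac32j,\qquad 2\sigma_j\le\eta_j\le3\sigma_j,\qquad (2j-5)\sigma_j\le t_j\le(2j-3)\sigma_j.
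\end{equation}
By the table, \eqref{ind} holds for $j=8,9$, and its first part also holds for $j=6,7$. The table shows in addition that $8\sigma_7\le t_7\le11\sigma_7$, and that for $4\le j\le9$,
\begin{equation}\label{crude}
0<\sigma_j\le0.09\,(3/2)^{j-4}j!,\qquad 0<\eta_j\le3\sigma_j,\qquad 0<t_j\le(2j+1)\sigma_j.
\end{equation}

Let $n\ge10$, and assume \eqref{ind} for $8\le j<n$. Then \eqref{crude} holds for $4\le j<n$, and
\[
\sigma_{n-3}\le\sigma_{n-2}/6,\qquad \sigma_{n-2}\le\sigma_{n-1}/6.75.
\]
We first bound $\Gamma_n:=\sum_{j=4}^{n-4}\sigma_j\sigma_{n-j}$. For $4\le j\le n/2$,
\[
\frac{\sigma_{n-j}}{\sigma_{n-2}}\le\Big(\frac43\Big)^{j-2}\frac{(n-j)!}{(n-2)!}\le\Big(\frac43\Big)^{j-2}\frac{j!}{(2j-2)!}.
\]
Hence $\Gamma_n\le0.02\,\sigma_{n-2}\sum_{j\ge4}u_j$, where $u_j=2^j(j!)^2/(2j-2)!$. We have $u_4=12.8$, $u_5<11.43$, and $u_{j+1}\le\frac45u_j$ for $j\ge5$. So $\Gamma_n\le1.4\,\sigma_{n-2}$. It follows that
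\begin{equation}\label{Cn}
-0.45\,\sigma_{n-1}\le C_n=\Gamma_n-2s_2\sigma_{n-2}-2s_3\sigma_{n-3}\le0.
\end{equation}

Next, $-M_n=0.6s_1(t_{n-1}+\eta_{n-1})+0.3\mathcal R_n$, where
\[
\mathcal R_n=q_2t_{n-2}+q_3t_{n-3}-\sum_{j=4}^{n-2}\eta_jt_{n-j}.
\]
By \eqref{crude}, the last sum lies between $0$ and $0.41\sigma_{n-2}+9.6\sigma_{n-3}+3(n+1)\Gamma_n$. Therefore
\begin{align*}
\mathcal R_n&\ge\big(3.74(2n-9)-0.41-4.2(n+1)\big)\sigma_{n-2}\ge-5.5\,\sigma_{n-2}\ge-\sigma_{n-1},\\
\mathcal R_n&\le3.75(2n-7)\sigma_{n-2}+4.58(2n-9)\sigma_{n-3}\le12\,\sigma_{n-1}.
\end{align*}
Moreover, $0.624\le0.6s_1\le0.625$ and $(2n-5)\sigma_{n-1}\le t_{n-1}+\eta_{n-1}\le(2n-2)\sigma_{n-1}$. We insert these bounds and \eqref{Cn} into $\alpha\sigma_n=-M_n-s_1\sigma_{n-1}+(1-b)C_n$, and obtain
\[
1.248n-4.92\le\frac{\alpha\sigma_n}{\sigma_{n-1}}\le1.25n+1.31.
\]
For $n\ge10$, this implies the first part of \eqref{ind}. The second part follows from $\eta_n=2\sigma_n+2s_1\sigma_{n-1}-C_n$ and \eqref{Cn}. For the third, \eqref{rec} gives
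\[
t_n=(2n-5\alpha)\sigma_n+\big[(n-1-5s_1)\sigma_{n-1}+5(1-b)C_n\big].
\]
Here $4.8<5\alpha<4.81$, and the bracket lies between $0$ and $n\sigma_{n-1}\le\frac43\sigma_n$. This closes the induction. In particular $\sigma_n/\sigma_{n-1}\to\infty$, which proves Lemma \ref{Lem.div}. \qed

\end{document}
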